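\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{times}

\newcommand{\rar}{\rightarrow}
\newcommand{\lar}{\longrightarrow}
\newcommand{\C}{{\mathbb C}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\Der}{{\rm Der}(-\log D)}
\newcommand{\pd}{{\rm pd}\,}
\newcommand{\sat}{{\rm sat}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\acod}{{\mathcal A}_e\mbox{\rm -codim}}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
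\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\demo}{\noindent{\bf Proof. }}

\begin{document}

\title{Homology of stable images and Mond's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent The image of a map germ from $\C^n$ to $\C^{n+1}$ is seldom a free divisor.
We show that, for a stable germ, its modules of logarithmic forms nevertheless have small projective dimension.
As a consequence we prove Mond's conjecture, which compares the ${\mathcal A}_e$-codimension with the image Milnor number,
for all germs with $n\leq 5$ and for germs of corank one in every dimension.
\end{abstract}
\maketitle

\section*{Introduction}

Let $f:(\C^n,S)\rar(\C^{n+1},0)$ be a holomorphic germ at a finite set $S$. Its {\em ${\mathcal A}_e$-codimension} is the
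dimension of the space of its first order deformations modulo coordinate changes in source and target, and $f$ is
{\em ${\mathcal A}$-finite} if this number is finite.
Suppose in addition that $n\leq 14$ (Mather's nice dimensions) or that $f$ has corank at most one. Then $f$ has a stable perturbation,
whose image is homotopically a wedge of $n$-spheres. The number of spheres is the {\em image Milnor number} $\mu_I(f)$.
{\em Mond's conjecture}, which originates in \cite{Mo1}, predicts that
$$\acod(f)\leq \mu_I(f),$$
with equality when $f$ is weighted homogeneous.
It is the counterpart for maps of the inequality $\tau\leq\mu$ for isolated hypersurface singularities.

The conjecture was proved for $n=2$ by de Jong and van Straten (\cite{JS}, see also \cite{Mo1}) and for $n=1$ by Mond (\cite{Mo2}).
For $n\geq 3$ it has been checked in special classes, such as fold maps (\cite{Ho}) and corank one germs of codimension one (\cite{CMW}),
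and it is known that $\mu_I(f)=0$ forces stability (\cite{GN}).
The closest result we know of is the recent work of Rim\'anyi (\cite{Ri}), which treats corank one germs from $\C^3$ to $\C^4$.

When the source has dimension at least that of the target, the analogous statement for discriminants is a theorem of Damon and Mond (\cite{DM}).
Their proof rests on the discriminant of a stable map being a free divisor, which makes a certain module of relative deformations Cohen--Macaulay.
Fern\'andez de Bobadilla, Nu\~no-Ballesteros and Pe\~nafort-Sanchis (\cite{BNP}) identified a module whose Cohen--Macaulayness would likewise give
the conjecture for images. The obstacle is that images are not free: already the Whitney umbrella is not.

Our argument has some resemblance to the approach of Simis and Toh\v aneanu (\cite{ST}), who study a divisor, free or not, through the homology of its gradient ideal $J$.
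They write down a short complex out of visible syzygies, one of them supplied by an Euler relation, and prove that it is a resolution by a numerical criterion.
When $J$ is not perfect they examine the module $J^{\sat}/J$.
For images, the visible syzygies are exterior products of logarithmic forms, and $J^{\sat}/J$ turns out to count the vanishing cycles.

Our goal is to prove Mond's conjecture {\em for $n\leq 5$ in any corank, and for corank one in any dimension}.
More precisely, if $g$ is a reduced equation of the image and $n\geq 3$, we obtain in these cases
$$\mu_I(f)=\dim_{\C} J_g^{\sat}/J_g,\qquad \acod(f)=\dim_{\C} J_g^{\sat}/\langle g,J_g\rangle .$$
This is Theorem~\ref{main}. It rests on Theorem~\ref{criterion}, Theorem~\ref{corank_one} and Theorem~\ref{any_corank}.
Germs of corank at least two with $6\leq n\leq 14$ are not covered.

The paper is divided into two sections.

The first one is homological. We recall the module of \cite{BNP} and build over it a complex of Buchsbaum--Rim type out of
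the logarithmic forms along the image $D$ of a stable unfolding. The outcome is that the conjecture holds as soon as
$\Omega^p(\log D)$ has projective dimension at most $p$ for $p\leq n-1$.
For all $p$, this is the condition called {\em tameness} in arrangement theory. It was used to show that critical sets are Cohen--Macaulay in
\cite{CDFV} and \cite{Wa}, and complexes of a similar shape occur in the theory of residual intersections (\cite{Ha}).

The second section establishes the bound on projective dimensions.
In corank one we extend Deligne's weight filtration (\cite{De}) across the points where $D$ does not have normal crossings.
Its quotients are alternating forms on the multiple point spaces, in the spirit of \cite{GM}, and tameness follows.
In higher corank the multiple point spaces are singular. There we use blow-ups modeled on Kleiman's iteration (\cite{Kl})
to control the same quotients for $p\leq 4$. The section ends with the proof of the main theorem, an example and a question.

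\section{Gradient ideals and logarithmic syzygies}

We work with complex analytic germs and small representatives of them. We write $\pd$ for projective dimension and
$J^{\sat}=J:\fm^{\infty}$ for the saturation of an ideal in a local ring.

We use the acyclicity lemma of \cite{PS} in the following form. Let $0\rar C_s\rar\cdots\rar C_0$ be a complex of finitely generated modules over a regular local ring.
If $\pd C_i\leq h-i$ for $i\geq 1$, and the modules $H_i$ with $i\geq1$ are supported in codimension at least $h$, then these $H_i$ vanish.

\subsection{Recap of stable maps.}
Let $F:(X,S)\rar (Y,0)$ be a finite germ between manifolds of dimensions $c$ and $N=c+1$.
Denote by $\theta_X$, $\theta_Y$ and $\theta(F)$ the modules of vector fields on $X$, on $Y$ and along $F$, and set
$$N_F:=\theta(F)/dF(\theta_X),\qquad T^1_F:={\rm coker}(\theta_Y\rar N_F).$$
Then $\acod(F)=\dim T^1_F$, and $F$ is {\em stable} if $T^1_F=0$.
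The {\em corank} of $F$ is the largest dimension of $\ker dF$ at a point of $S$.
Call an ${\mathcal A}$-finite germ $f:(\C^n,S)\rar(\C^{n+1},0)$ {\em admissible} if $n\leq 14$ or $f$ has corank at most one.
The following facts are standard, and \cite{MN} is a reference for all of them.

\begin{enumerate}
\item[(S1)] Stability is an open condition, and every unfolding of a stable germ is trivial.
Two stable germs between spaces of the same dimensions are isomorphic if their fibers over the origin are isomorphic as schemes (\cite{Ma}).
\item[(S2)] An ${\mathcal A}$-finite germ $f$ is finite, is stable away from the origin of the target, and has a stable unfolding
$F(z,u)=(f_u(z),u)$, with $u\in U=(\C^r,0)$.
\item[(S3)] If $f$ is admissible, then $f_u$ is stable for general $u$, and each stable germ of each $f_u$ is weighted homogeneous in suitable coordinates.
For general small $u$, the number $\mu_I(f)$ is the sum of the Milnor numbers of a defining equation $g_u$ of the image of $f_u$
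at its critical points in a Milnor ball lying outside $g_u=0$ (\cite{Si,Mo1}).
\end{enumerate}

Let $G$ be a reduced equation of $D=F(X)$. As in \cite{Sa}, $\Der$ is the module of vector fields $\delta$ with $\delta(G)\in\langle G\rangle$,
and $\Omega^p(\log D)$ consists of the meromorphic $p$-forms $\omega$ such that $G\omega$ and $dG\wedge\omega$ are holomorphic.
These modules are reflexive, and $\Omega^{\bullet}(\log D)$ is closed under exterior product and under contraction with $\Der$.

The next lemma is well known. We include the proof since we need its first assertion in this precise form.

\begin{lem}\label{stable}
Let $F$ be stable. Then:
\begin{itemize}
\item[{\rm (i)}] For $z\in X$, the map $T_zX\rar {\rm Hom}(\ker dF_z,{\rm coker}\,dF_z)$ induced by $d^2F_z$ is onto.
Hence the points of corank $i$ have codimension $i(i+1)$ in $X$.
\item[{\rm (ii)}] The sequence $0\rar\Der\rar\theta_Y\rar N_F\rar 0$ is exact and $\pd\Der\leq 1$.
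\end{itemize}
\end{lem}
\demo
(i) Center the coordinates at $z$ and view a linear map $L:\C^c\rar\C^N$ as a vector field along $F$.
By stability, $L=dF(\xi)+\eta\circ F$ for some vector fields $\xi,\eta$. Differentiating at $z$ in a direction $v\in\ker dF_z$ gives
$L(v)\equiv d^2F_z(\xi(z),v)$ modulo the image of $dF_z$. This is the first assertion. It says that $dF$ is transverse to the rank strata
of $(c+1)\times c$ matrices, whence the second.

(ii) By (i) and the Hilbert--Burch theorem, $N_F$ is isomorphic to the ideal of maximal minors of $dF$. So it is torsion-free and has
projective dimension at most $1$ over $\cO_X$. A vector field on $Y$ therefore vanishes in $N_F$ if and only if it is tangent to $D$ at general points.
This gives the sequence. Since $N_F$ has depth at least $N-2$, its projective dimension over $\cO_Y$ is at most $2$, and the bound follows.
\qed

\subsection{The saturation of the gradient ideal.}\label{setup}
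For the rest of this section $f$ is admissible, $n\geq 2$, and $F$ is a stable unfolding of $f$. Thus $Y=\C^{n+1}\times U$ has coordinates $(y,u)$, and $N=n+1+r$.
By (S1) and (S2), $g:=G(y,0)$ is a reduced equation of the image of $f$. Every such equation arises by multiplying $G$ by a unit.
Let $J_g\subset\cO_{n+1}:=\cO_{\C^{n+1},0}$ be the gradient ideal of $g$, and put
$$J_y:=\langle G_{y_1},\ldots,G_{y_{n+1}}\rangle\subset I_G:=\langle G,\,J_y,\,G_{u_1},\ldots,G_{u_r}\rangle,\qquad \cT:=I_G/J_y.$$
The generators $-G,G_{u_1},\ldots,G_{u_r}$ of $\cT$ give a presentation
\begin{equation}\label{presentation}
\Der\lar\cO_Y^{\,r+1}\lar\cT\rar 0,\qquad \delta\mapsto\bigl(\delta(G)/G,\ \delta(u_1),\ldots,\delta(u_r)\bigr).
\end{equation}
This is the module of \cite{BNP}. The next proposition is essentially contained in \cite{Da,DM,BNP}.

\begin{prop}\label{module}
Let $\bar I\subset\cO_{n+1}$ be the restriction of $I_G$ to $u=0$. Then:
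\begin{itemize}
\item[{\rm (i)}] $\cT=\cO_Y/J_y$ outside $D$, and $\cT$ vanishes at each point $(y,u)\in D$ such that $f_u$ is stable at $y$.
The module $\cT/u\cT$ has finite length.
\item[{\rm (ii)}] $\cT/u\cT\simeq\bar I/J_g$, and $\bar I=J_g^{\sat}$ if $n\geq 3$.
\item[{\rm (iii)}] $T^1_f\simeq\bar I/\langle g,J_g\rangle$.
\end{itemize}
\end{prop}
\demo
(i) The first assertion is clear. At a point as in the second, $F$ is a trivial unfolding of a weighted homogeneous germ.
So $\Der$ contains fields $\delta_1,\ldots,\delta_r$ dual to $du_1,\ldots,du_r$. It also contains an Euler field $\chi$ which kills the $u_i$, vanishes at the point
and multiplies some local equation of $D$ by a nonzero constant. Because $\chi$ vanishes at the point, $\chi(G)/G$ is a unit.
Hence the first map in (\ref{presentation}) is onto. The last assertion follows, since the critical points of $g$ near the origin lie on $g=0$.

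(ii) The syzygy module of $G$ and its partial derivatives is $\Der$. By Lemma~\ref{stable}, $\cO_Y/I_G$ has a free resolution of length at most $3$.
Its restriction to $u=0$ is acyclic off the origin, where the unfolding is trivial. As $n+1\geq 3$, it is acyclic.
Thus $I_G/uI_G=\bar I$, which gives the isomorphism, and $\pd\cO_{n+1}/\bar I\leq 3$.
For $n\geq 3$ this makes $\bar I$ saturated, while $\bar I/J_g$ has finite length.

(iii) By (\ref{presentation}) and Lemma~\ref{stable}, the module $I_G/\langle G,J_y\rangle$ is the quotient of $N_F=\theta_Y/\Der$
by the $\cO_Y$-span of the fields $\partial/\partial y_j$. Since $F$ unfolds $f$, one has $N_F/uN_F=N_f$. Now reduce modulo $u$.
\qed

\subsection{A complex of Buchsbaum--Rim type.}
If $D$ were free, $\cT$ would be resolved by the Buchsbaum--Rim complex of the map in (\ref{presentation}).
In general we replace the exterior powers in that complex by modules of logarithmic forms.

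\begin{thm}\label{criterion}
Suppose that $\pd\Omega^p(\log D)\leq p$ for all $p\leq n-1$. Then $\cT$ is a finite free $\cO_U$-module and
$\mu_I(f)=\dim\bar I/J_g$.
\end{thm}
\demo
Set $\vartheta_0:=dG/G$ and $\vartheta_i:=du_i$ for $1\leq i\leq r$. Let $P_j$ be the space of forms of degree $j$ in indeterminates $T_0,\ldots,T_r$. Put
$$C_0:=\Omega^N(\log D)^{r+1},\qquad C_1:=\Omega^{N-1}(\log D),$$
$$C_{n+1-p}:=\Omega^p(\log D)\otimes_{\C}P_{n-1-p}\qquad(0\leq p\leq n-1).$$
The map $C_1\rar C_0$ is $\omega\mapsto(\vartheta_i\wedge\omega)_i$. The map $C_2\rar C_1$ is the product with $\vartheta_0\wedge\cdots\wedge\vartheta_r$.
The remaining maps are $\sum_i\vartheta_i\wedge\partial/\partial T_i$. This is a complex.
Contraction with $dy\wedge du/G$ identifies $\Der$ with $C_1$, and $C_1\rar C_0$ with the first map of (\ref{presentation}). Hence $H_0(C)=\cT$.

\smallskip

{\sc Claim.} The complex is exact outside the support of $\cT$.

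\smallskip

At such a point there are $\delta_0,\ldots,\delta_r\in\Der$ dual to $\vartheta_0,\ldots,\vartheta_r$.
Contraction with the $\delta_i$ and multiplication by the $\vartheta_i$ satisfy the Clifford relations. Therefore
$$\Omega^{\bullet}(\log D)=\textstyle\bigwedge^{\bullet}\otimes_{\C} B^{\bullet},$$
where $\bigwedge^{\bullet}$ is the exterior algebra on the $\vartheta_i$ and $B^{\bullet}$ is the common kernel of the contractions. Clearly $B^j=0$ for $j>n$.
The part $C_{n+1}\rar\cdots\rar C_2$ is the sum, over $0\leq j\leq n-1$, of $B^j$ tensored with the strand of degree $n-1-j$ of the polynomial de Rham complex in $T_0,\ldots,T_r$.
Strands of positive degree are exact, so this part resolves $B^{n-1}$. Finally,
$$C_1=\textstyle(\bigwedge^{r+1}\otimes B^{n-1})\oplus(\bigwedge^{r}\otimes B^{n}).$$
Here $B^{n-1}$ maps isomorphically onto the first summand, and the second summand maps isomorphically onto $C_0$. This proves the claim.

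\smallskip

By Proposition~\ref{module} (i), the support of $\cT$ is finite over $U$, so it has codimension at least $n+1$.
By the hypothesis and Lemma~\ref{stable}, $\pd C_i\leq n+1-i$ for every $i$. The acyclicity lemma shows that $C$ is a resolution of $\cT$, and then $\pd\cT\leq n+1$.
Thus $\cT$ is zero or Cohen--Macaulay of dimension $r$, hence free over $\cO_U$.
Its fiber at $u=0$ is $\bar I/J_g$. By Proposition~\ref{module} (i) and (S3), its fiber at a general $u$ has dimension $\mu_I(f)$.
\qed

\section{Logarithmic forms along a stable image}

In this section $F:X\rar Y$ is a finite representative of a stable germ, and is stable at every point.
We take $Y\subset\C^N$ to be a ball and $X\subset\C^c$ to be open, so that $X$ is Stein.
Let $\Sigma\subset Y$ be the image of the points of corank at least two, and let $V:=Y\setminus\Sigma$. By Lemma~\ref{stable},
\begin{equation}\label{seven}
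{\rm codim}_Y\,\Sigma\geq 7.
\end{equation}
The pullback of $\Omega^p(\log D)$ to $Y\times\C$ is a direct summand of $\Omega^p(\log (D\times\C))$.
In bounding projective dimensions we may therefore multiply $F$ by an identity map.
We do so, and assume that $N\geq 3$ and that $N$ is at least twice the length of every fiber.

\subsection{Corank one}

\subsubsection{Recap of multiple points.}
Consider the space of pairs $(P,Q)$ of polynomials in one variable $x$, with $P$ monic of degree $\mu$ and $\deg Q<\mu$. The projection
$$\{(x,P,Q)\,|\,P(x)=Q(x)=0\}\lar\{(P,Q)\}=\C^{2\mu}$$
is stable, and its fiber over $(P_0,0)$ has algebra $\C[x]/\langle P_0\rangle$.
By (S1), the germ of $F$ over any point of $V\cap D$ is the product of such a germ with an identity map.
We call this {\em the model}, and omit the trivial factor from the notation.

Let $D^k\subset X^k$ be the closure, over $V$, of the set of $k$-tuples of distinct points with the same image (\cite{MM}).
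It carries an action of the symmetric group ${\mathfrak S}_k$ and a finite map $\epsilon:D^k\rar V$.
In the model, $D^k$ is the space of all $(x_1,\ldots,x_k,\tilde P,\tilde Q)$, where
$$P=\tilde P\cdot\textstyle\prod_i(x-x_i),\qquad Q=\tilde Q\cdot\prod_i(x-x_i).$$
So $D^k$ is empty or smooth of dimension $N-k$.
Let $A\subset D^k$ be the divisor of tuples with a repeated point. In the model it has equation $\Delta:=\prod_{i<j}(x_j-x_i)$.
We denote by
$$\cS_k^q\subset\epsilon_*\Omega^q_{D^k}$$
the sheaf of alternating $q$-forms, i.e., the summand on which ${\mathfrak S}_k$ acts by the sign character.

\begin{lem}\label{alternating}
\begin{itemize}
\item[{\rm (i)}] $\cS_k^q$ is a direct summand of $\epsilon_*\bigl(\Omega^q_{D^k}(\log A)(-A)\bigr)$.
\item[{\rm (ii)}] There is an isomorphism $\omega_{D^k}\simeq\cO_{D^k}(-2A)$ which anticommutes with transpositions.
\end{itemize}
\end{lem}
\demo
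(i) The sheaf $\Omega^q_{D^k}(\log A)(-A)$ consists of the holomorphic forms whose pullback to each component of $A$ vanishes.
It contains the alternating forms, because each component is fixed pointwise by a transposition. So $\cS_k^q$ is its alternating part.

(ii) Away from $A$, the manifold $D^k$ is cut out transversally in $X^k\times Y$ by the $kN$ functions $y-F(z_i)$.
Let $s$ be the corresponding Poincar\'e residue of the standard volume form. A transposition multiplies $s$ by $(-1)^{c+N}=-1$.
In the model, $s$ agrees up to a unit with the residue of the volume form of $\C^k\times Y$ with respect to the equations $P(x_i),Q(x_i)$.
On the other hand, the successive divided differences of $P$ and $Q$ cut out $D^k$ transversally everywhere.
The values of a polynomial are obtained from its divided differences by a triangular matrix of determinant $\Delta$. Hence $\Delta^2s$ generates $\omega_{D^k}$.
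\qed

\subsubsection{The weight filtration.}
Let $V^{\circ}\subset V$ be the open set over which $F$ is an immersion. There $D$ has normal crossings.
Recall from \cite{De} that on $V^\circ$ the sheaf $\Omega^p(\log D)$ is filtered by the number $k$ of logarithmic poles,
and that the $k$-fold residue $\Res_k$ identifies the $k$th quotient with $\cS_k^{p-k}$.
Define $W_k\subset\Omega^p(\log D)|_V$ to be the subsheaf of forms which lie in the $k$th step of this filtration on $V^{\circ}$.

\begin{thm}\label{corank_one}
\begin{itemize}
\item[{\rm (i)}] On $V$ one has $W_0=\Omega^p_V$, $W_p=\Omega^p(\log D)$, and $W_k/W_{k-1}\simeq\cS_k^{p-k}$ for $1\leq k\leq p$.
\item[{\rm (ii)}] If $F$ has corank at most one, then $\pd\Omega^p(\log D)\leq p$ for every $p$.
\end{itemize}
\end{thm}
\demo
(i) The description of $W_p$ is clear, and that of $W_0$ follows from Hartogs' theorem.
We must show that the residue of a form in $W_k$ extends holomorphically to $D^k$, and that every alternating form is locally such a residue.

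{\em Residues are holomorphic.} In the model, a point of $D^k$ lies outside $\epsilon^{-1}(V^{\circ})$ when $P$ and $Q$ have a common double root.
This happens along $A$, or when some $x_i$ is a common root of $\tilde P$ and $\tilde Q$, or when $\tilde P$ and $\tilde Q$ have a common double root.
The last two conditions have codimension at least two. So it suffices to work at a general point of $A$.
There $D$ is a Whitney umbrella with $k-2$ transverse sheets:
$$G=G_0\,w_3\cdots w_k,\qquad G_0=v_0^2-tv_1^2,$$
and $D^k$ is the double cover $t=x^2$ of $\{v=w=0\}$.

Let $\omega\in W_k$. Write the holomorphic form $G\omega$ as $\alpha\wedge dv_0\wedge dv_1\wedge dw_3\wedge\cdots\wedge dw_k$ plus terms
lacking one of these differentials, where $\alpha$ involves none of them. For $x\neq 0$ the two sheets of the umbrella are $v_0\pm xv_1=0$, so
$$\Res_k\,\omega=\pm\frac{1}{2x}\,\alpha|_{v=w=0}.$$
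Since $\omega$ is logarithmic, $dG_0\wedge G\omega$ is divisible by $G_0$. At the points with $t=v_0=0$ one has $G_0=0$ and $dG_0=-v_1^2\,dt$.
Hence $dt\wedge G\omega$ vanishes at those points, and so does $dt\wedge\alpha$. It follows that $\alpha|_{v=w=0}=t\alpha'+dt\wedge\alpha''$
with $\alpha',\alp''$ holomorphic. As $t=x^2$, the residue is holomorphic.

{\em Residues are arbitrary.} In the model, let $Y^{(k)}$ be the manifold of all $(x_1,\ldots,x_k,\tilde P,Q)$ with $P=\tilde P\prod_i(x-x_i)$.
It is finite and flat over $Y$, and it contains $D^k$ as a closed submanifold.
Given a germ $\alpha$ of $\cS_k^{p-k}$, extend it to a holomorphic form $\tilde\alpha$ on $Y^{(k)}$ near the fiber, and set
$$\omega:=\frac{1}{k!}\,{\rm Trace}_{Y^{(k)}/Y}\Bigl(\frac{dQ(x_1)}{Q(x_1)}\wedge\cdots\wedge\frac{dQ(x_k)}{Q(x_k)}\wedge\tilde\alpha\Bigr).$$
Traces of holomorphic forms are holomorphic, so $\omega$ is holomorphic outside $D$.
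Where $P$ has simple roots, the cover is \'etale and the values of $Q$ at the roots of $P$ are equations for the sheets of $D$.
There $\omega$ is logarithmic, has weight at most $k$, and has $k$-fold residue $\alpha$.
The locus where $P$ has simple roots is dense in every $D^j$. Hence $\omega$ is logarithmic by Hartogs' theorem, it belongs to $W_k$, and $\Res_k\,\omega=\alpha$.

(ii) Here we may take $V=Y$. The module $\cS_k^{p-k}$ is a direct summand of $\epsilon_*\Omega^{p-k}_{D^k}$, which is zero or Cohen--Macaulay of codimension $k$.
So its projective dimension is at most $k\leq p$, and (i) gives the result.
\qed

\subsection{Arbitrary corank}

We now work in bounded derived categories of coherent sheaves, and use duality for proper maps (\cite{RRV}).
A complex is {\em assembled from} a list of complexes if it is obtained from members of the list by finitely many extensions.
It is {\em connective} if its cohomology sheaves vanish in positive degrees. We shrink $Y$ around the origin whenever necessary.

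\subsubsection{Crossing the corank two locus.}

\begin{defn}
A complex $\cP$ on $Y$ has {\em width} $p$ if it is isomorphic to a complex of free modules placed in degrees $-p,\ldots,0$.
Equivalently, both $\cP$ and $R\mathcal{H}om(\cP,\cO_Y)[p]$ are connective.
A complex on $V$ is {\em $p$-extendable} if it is the restriction of a complex of width $p$.
\end{defn}

Note that a $p$-extendable complex $\cF$ is $(p+1)$-extendable, and so is $\cF[1]$.

\begin{lem}\label{extension}
Let $p\leq 4$ and let $\iota:V\rar Y$ be the inclusion.
\begin{itemize}
\item[{\rm (i)}] A complex assembled from $p$-extendable complexes is $p$-extendable.
\item[{\rm (ii)}] If $\cF$ is a $p$-extendable sheaf, then $\iota_*\cF$ is coherent and $\pd\iota_*\cF\leq p$.
In particular, direct summands of $\cF$ are $p$-extendable.
\end{itemize}
\end{lem}
\demo
(i) Let $\cP',\cP''$ be free complexes in degrees $-p,\ldots,0$. A morphism $\cP''|_V\rar\cP'|_V[1]$ is an element of $H^1(V,{\mathcal H})$,
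where ${\mathcal H}=\mathcal{H}om(\cP'',\cP')$ is a free complex in degrees $\geq -p$.
By (\ref{seven}) and Scheja's theorem (\cite{Sc}), $H^i_{\Sigma}(Y,\cO_Y)=0$ for $i\leq 6$. As $p+2\leq 6$, this gives $H^2_{\Sigma}(Y,{\mathcal H})=0$.
So the morphism extends to $Y$, and the resulting extension of $\cP''$ by $\cP'$ has width $p$.

(ii) A free complex in degrees $-p,\ldots,0$ extending $\cF$ is acyclic off $\Sigma$, hence acyclic.
The module it resolves has depth at least $7-p\geq 2$ along $\Sigma$, so it equals $\iota_*\cF$.
\qed

\smallskip

In view of Theorem~\ref{corank_one} (i), our task is to show that $\cS_k^q$ is $(k+q)$-extendable when $k+q\leq 4$.
For $k=1$ this is clear, since $\pd F_*\Omega^q_X\leq 1$.

For $k\geq 2$ we use the following standard computation. Let $\rho$ be the blow-up of a manifold along a regularly embedded subspace of codimension $c\geq 2$,
with ideal $\cI$, normal bundle $\cN$ and exceptional divisor $E$. The relative dualizing sheaf is $\cO((c-1)E)$, and
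\begin{equation}\label{blowup}
R\rho_*\cO(jE)=\cI^{-j}\quad(j\leq 0),\qquad R\rho_*\cO(jE)=\cO\quad(0\leq j\leq c-1).
\end{equation}
For $j\geq c$, the complex $R\rho_*\cO(jE)$ is assembled from $\cO$ and
\begin{equation}\label{blowup2}
(\Sym^i\cN\otimes\det\cN)[1-c],\qquad 0\leq i\leq j-c .
\end{equation}
The last two statements follow by induction from $\cO_E(jE)=\cO_{{\mathbb P}(\cN)}(-j)$.

\subsubsection{Double points.}
Let $B$ be the blow-up of $X\times X$ along the diagonal, with exceptional divisor $E$, and write $\cO(1):=\cO(-E)$.
Let $z_1,z_2$ be the two projections to $X$. There is a tautological sequence
$$0\rar\cO(-1)\lar\cO^{\,c}\lar\cQ\rar 0,$$
in which $\cO(-1)$ is the line containing $z_2-z_1$. The difference $F(z_2)-F(z_1)$ is a section of $\cO(1)^N$.
Let $K\subset B$ be its zero scheme, and let $\varphi:=F\circ z_1:K\rar Y$. This map is proper.

\begin{lem}\label{double}
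\begin{itemize}
\item[{\rm (i)}] $K$ is smooth of dimension $N-2$ and transverse to $E$, and $\omega_K\simeq\cO(2)$.
Over $V$ one has $K=D^2$ and $E\cap K=A$.
\item[{\rm (ii)}] $H^i(K\times X^j,\cO(m))=0$ whenever $i\geq 1$, $i+m\geq 0$ and $j\geq 0$.
\end{itemize}
\end{lem}
\demo
(i) If $z_1\neq z_2$ have the same image, then stability, applied to locally constant vector fields along $F$, shows that the images of $dF_{z_1}$ and $dF_{z_2}$ span $\C^N$.
On $E$, in a chart $z_2=z_1+tv$, the section equals $dF_{z_1}(v)$. Its differential at a zero is onto by Lemma~\ref{stable} (i).
This proves smoothness and transversality. Adjunction gives $\omega_K\simeq\cO((c-1)E-NE)=\cO(2)$.
Over $V$ the map $K\rar D^2$ is finite and birational, hence an isomorphism.

(ii) The same vanishing holds on $B\times X^j$, by (\ref{blowup}) and (\ref{blowup2}), since $X$ is Stein.
The Koszul complex assembles $\cO_K(m)$ from the complexes $\cO_B(m-s)[s]$, $s\geq 0$, and the vanishing passes to $K$.
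\qed

\smallskip

It is convenient to record this as a form of Castelnuovo--Mumford regularity.
Let $\bD_{\ell}$ be the class of complexes on $K\times X^j$ assembled from the complexes $\cO(m)[s]$ with $s\geq 0$ and $m+s\geq-\ell$. Plainly
$$\bD_{\ell}\subset\bD_{\ell+1},\qquad \bD_{\ell}[1]\subset\bD_{\ell-1},\qquad \bD_{\ell}(1)=\bD_{\ell-1},\qquad
\bD_{\ell}\Lotimes\bD_{\ell'}\subset\bD_{\ell+\ell'}.$$
By Lemma~\ref{double} (ii),
\begin{equation}\label{vanishing}
H^i(K\times X^j,\cF)=0\qquad\mbox{for } \cF\in\bD_1 \mbox{ and } i\geq 1.
\end{equation}
If moreover $\cF$ has proper support over $Y$, its direct image on $Y$ is therefore connective.

\begin{prop}\label{k2}
$\cS_2^q$ is $(2+q)$-extendable for $q\leq 2$.
\end{prop}
\demo
The dual of $R\varphi_*\cO(m)$ is $R\varphi_*\cO(2-m)[-2]$. So, by (\ref{vanishing}), $R\varphi_*\cO(m)$ has width $2$ for $-1\leq m\leq 3$.
Next, $\Omega^1_B(\log E)\simeq\cO^c\oplus\cO(-1)^c$, which gives the conormal sequence
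\begin{equation}\label{conormal}
0\rar\cO_K(-1)^N\lar\cO_K^{\,c}\oplus\cO_K(-1)^c\lar\Omega^1_K(\log E)\rar 0.
\end{equation}
Taking exterior powers, $\Omega^q_K(\log E)(-E)$ is assembled from complexes $\cO(m)[s]$ with $1-q\leq m\leq 1$ and $0\leq s\leq q$.
Its direct image thus has width $2+q$. Now apply Lemma~\ref{alternating} (i) and Lemma~\ref{extension}.
\qed

\subsubsection{Triple points.}
Let $z_3$ be the last coordinate on $K\times X$, and let $\Gamma\subset K\times X$ be the reduced union of the graphs $z_3=z_1$ and $z_3=z_2$.
Denote by $\cI$ its ideal.

The image of $z_3-z_1$ in $\cQ$ is a regular section. Let $\Lambda$ be its zero locus and $\cJ$ the ideal of $\Lambda$.
On $\Lambda$, both $z_3-z_1$ and $z_3-z_2$ are sections of $\cO(-1)$, and $\Gamma$ is the divisor of their product.
Thus $\Gamma$ is regularly embedded in codimension $c$, and $\cI/\cJ\simeq\cO_{\Lambda}(2)$. Its normal bundle $\cN$ fits in a sequence
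\begin{equation}\label{normal}
0\rar\cQ^*\otimes\cO_{\Gamma}\lar\cN^*=\cI/\cI^2\lar\cO_{\Gamma}(2)\rar 0.
\end{equation}
In particular $\det\cN\simeq\cO_{\Gamma}(-1)$.

Let $\rho:B'\rar K\times X$ be the blow-up along $\Gamma$, with exceptional divisor $E'$.
The components of $F(z_3)-F(z_1)$ lie in $\cI$, so they define a section of $\cO(-E')^N$.
Let $\bK$ be the Koszul algebra of this section; its term in degree $-j$ is a sum of copies of $\cO(jE')$. For $b=0,1,2$, set
$$\cM_b:=R\rho_*\bigl(\bK(-bE')\bigr).$$
This complex has finite support over $K$. Write $M_b$ for its direct image on $K$.
The dual of $\bK$ is $\bK(-NE')[-N]$ and $N=c+1$, so duality gives
\begin{equation}\label{duality}
R\mathcal{H}om(M_b,\cO_K)\simeq M_{2-b}[-1].
\end{equation}

\begin{lem}\label{regularity}
\begin{itemize}
\item[{\rm (i)}] $\cI$ and all the $\bigwedge^a\cN^*$ belong to $\bD_1$.
\item[{\rm (ii)}] The cocone of $\cI\Lotimes\cI\rar\cI^2$ belongs to $\bD_1$, and $\cI^2\in\bD_2$.
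\item[{\rm (iii)}] $\cM_0,\cM_1\in\bD_1$ and $\cM_2\in\bD_2$. The cocone of $\cI^2\rar\cM_2$ belongs to $\bD_1$.
\end{itemize}
Here the cocone of a morphism is its cone shifted by $[-1]$.
\end{lem}
\demo
(i) The Koszul complex of $\cO^c\rar\cO(1)$ assembles $\bigwedge^a\cQ^*$ from complexes $\cO(-1-s)[s]$, $s\geq 0$. So $\bigwedge^a\cQ^*\in\bD_1$.
The Koszul resolution of $\cJ$ by these bundles gives $\cJ\in\bD_1$, and hence $\cO_{\Lambda}\in\bD_0$.
As $\cI/\cJ\simeq\cO_{\Lambda}(2)$, we get $\cI\in\bD_1$ and $\cO_{\Gamma}\in\bD_0$. The assertion about $\bigwedge^a\cN^*$ now follows from (\ref{normal}).

(ii) The cohomology sheaves of the cocone are ${\rm Tor}_{i+2}(\cO_{\Gamma},\cO_{\Gamma})=\bigwedge^{i+2}\cN^*$, in degrees $-i\leq 0$.
So it lies in $\bD_1$. Since $\cI\Lotimes\cI\in\bD_2$, also $\cI^2\in\bD_2$.

(iii) The complex $\cM_b$ is assembled from $R\rho_*\cO((j-b)E')[j]$, $0\leq j\leq c+1$.
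By (\ref{blowup}) and (\ref{blowup2}), apart from complexes $\cO[j]$ the constituents are the following:
$$\begin{array}{ll}
b=0: & \cO_{\Gamma}(-1)[1],\quad \cO_{\Gamma}(-1)[2],\quad \cN(-1)[2];\\[2pt]
b=1: & \cI,\quad \cO_{\Gamma}(-1)[2];\\[2pt]
b=2: & \cI^2,\quad \cI[1].
\end{array}$$
The tautological sequence gives $\cQ\in\bD_0$, so $\cN\in\bD_2$ by the dual of (\ref{normal}). This proves the first sentence.
For $b=2$, the cocone of $\cI^2\rar\cM_2$ is assembled from $\cI$ and the $\cO[j-1]$ with $j\geq 2$.
\qed

\smallskip

We next identify these objects over $V$.

\begin{lem}\label{triple}
Over $V$, the complex $\bK$ is a resolution of $\cO_{D^3}$, and on $D^3$ one has $A=E+E'$. Moreover, $\Omega^1_{D^3}(\log A)$ is assembled from
$$\cO,\quad \cO(E),\quad \cO(E'),\quad \cO(E)[1],\quad \cO(E')[1].$$
\end{lem}
\demo
Work in the model, near one fiber. Then $x$ is a function on $X$ separating the points of that fiber.
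If $w$ is a general linear map $Y\rar\C^{c-1}$, then $(x,w\circ F)$ is a coordinate system at each of these points. Put
$$x_i:=x(z_i),\qquad w':=w(F(z_3))-w(F(z_1)),\qquad \pi:=(x_3-x_1)(x_3-x_2).$$
On $K\times X$, the ideal $\cI$ is generated by $w'$ and $\pi$. The components of $F(z_3)-F(z_1)$ generate the ideal
$\langle w',\,\pi\tilde P(x_3),\,\pi\tilde Q(x_3)\rangle$, where $(x_1,x_2,\tilde P,\tilde Q)$ are the coordinates on $K=D^2$.
Hence the zero scheme of our section lies in the chart of $B'$ where $w'=\pi\beta$, with $\beta=(\beta_1,\ldots,\beta_{c-1})$.
This chart is smooth over $K$, with relative coordinates $x_3,\beta$, and $E'$ is given by $\pi=0$.
The zero scheme is $\beta=\tilde P(x_3)=\tilde Q(x_3)=0$. This is $D^3$, and it has the expected codimension $N$. The first sentence follows.

Let $\Theta$ be the sheaf of vector fields on $B'$ tangent to $E+E'$, and let $\psi:B'\rar K$ be the projection. Near $D^3$ there are exact sequences of vector bundles
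$$0\rar\cO(-E')^c\lar\Theta\lar\psi^*T_K(-\log E)\rar 0,$$
$$0\rar T_{D^3}(-\log A)\lar\Theta|_{D^3}\lar\cO(-E')^N\rar 0.$$
For the first, note that the relative fields tangent to $E'$ have basis $\pi\,\partial/\partial x_3$, $\partial/\partial\beta_i$.
The differential of $\rho$ maps this basis to a basis of $\cO(-E')\otimes z_3^*T_X=\cO(-E')^c$.
A field $\zeta$ on $K$ tangent to $E$ lifts to $\zeta+\lambda(x_3)\,\partial/\partial x_3\in\Theta$, where $\lambda$ is the polynomial of degree at most one
with $\lambda(x_i)=\zeta(x_i)$ for $i=1,2$. Its coefficients are holomorphic because $x_1-x_2$ divides $\zeta(x_1-x_2)$.
In the second sequence the last term is the normal bundle of $D^3$. It is spanned by the $\partial/\partial\beta_i$ and the derivatives with respect to
the constant terms of $\tilde P$ and $\tilde Q$, all of which lie in $\Theta$.

Dualizing the two sequences and using (\ref{conormal}) gives the last assertion.
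\qed

\begin{prop}\label{k3}
$\cS_3^0$ is $3$-extendable and $\cS_3^1$ is $4$-extendable.
\end{prop}
\demo
By (\ref{duality}), the dual of $R\varphi_*M_b(m)$ is $R\varphi_*M_{2-b}(2-m)[-3]$.
Lemma~\ref{regularity} and (\ref{vanishing}) then show that
\begin{equation}\label{width3}
R\varphi_*M_b(m)\ \mbox{ has width } 3 \mbox{ for } (m,b)=(1,1),\ (0,1),\ (1,0),\ (1,2).
\end{equation}
By Lemma~\ref{triple}, this complex restricts on $V$ to $\epsilon_*\cO_{D^3}(-mE-bE')$. Thus $\epsilon_*\cO_{D^3}(-A)$ is $3$-extendable.
By the same lemma, $\Omega^1_{D^3}(\log A)(-A)$ is assembled from $\cO(-E-E')$, $\cO(-E')$, $\cO(-E)$ and their shifts by $[1]$.
So its direct image is $4$-extendable. Conclude by Lemma~\ref{alternating} (i) and Lemma~\ref{extension}.
\qed

\subsubsection{Quadruple points.}
We obtain these as the double points of the map $D^3\rar D^2$.
The product of $\bK$ gives a commutative multiplication
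$$\nu:M_1\Lotimes M_1\lar M_2 .$$

\begin{lem}\label{surjective}
The complex $R\varphi_*\bigl((M_1\Lotimes M_1)(1)\bigr)$ has width $4$, and $\nu$ induces a surjection
$H^0\bigl(K,(M_1\Lotimes M_1)(1)\bigr)\rar H^0(K,M_2(1))$.
\end{lem}
\demo
Write $\boxtimes$ for the derived external product on $K\times X\times X$, taken over $K$.
Then $M_1\Lotimes M_1$ is the direct image of $\cM_1\boxtimes\cM_1\in\bD_2$.
So the complex in the statement is connective. By (\ref{duality}), it is isomorphic to its dual shifted by $[4]$. Hence it has width $4$.

Let $e:K\times X\rar K\times X\times X$ be the diagonal. Its ideal has a Koszul resolution by trivial bundles, so it lies in $\bD_0$, and $e_*$ preserves each class $\bD_{\ell}$.
Consider the composite
$$\cI\boxtimes\cI\lar e_*(\cI\Lotimes\cI)\lar e_*\cI^2\lar e_*\cM_2.$$
The cocone of the first map is the derived tensor product of $\cI\boxtimes\cI$ with the ideal of the diagonal, so it lies in $\bD_2$.
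The cocones of the other two lie in $\bD_1$, by Lemma~\ref{regularity}. Thus the cocone of the composite lies in $\bD_2$.
After twisting by $\cO(1)$, the composite is therefore onto on $H^0$, by (\ref{vanishing}).
But it factors through $\cM_1\boxtimes\cM_1$, since $\cO\rar\bK$ is a map of algebras.
\qed

\begin{prop}\label{k4}
$\cS_4^0$ is $4$-extendable.
\end{prop}
\demo
Let $\Sym^2M_1$ be the direct summand of $M_1\Lotimes M_1$ on which the exchange $\tau$ of the two factors acts trivially. The map $\nu$ factors through it.
Let $\cP$ be the cocone of
$$R\varphi_*\bigl((\Sym^2M_1)(1)\bigr)\lar R\varphi_*M_2(1).$$
The source has width $4$, the target has width $3$, and the map is onto in degree zero, by Lemma~\ref{surjective} and (\ref{width3}). Hence $\cP$ has width $4$.

Let $\tau$ also denote the transposition $(3\,4)$. Write $\epsilon_*\cO_{D^4}(-A)=\cG^+\oplus\cG^-$, where $\tau$ acts on $\cG^{\pm}$ as $\pm1$.

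\smallskip

{\sc Claim.} $\cP|_V\simeq\cG^+$.

\smallskip

Over $V$, the complex $M_b$ is the direct image of $\cO_{D^3}(-bE')$. In the model it is the $\cO_K$-module $\cO_K[x]/\langle\tilde P,\tilde Q\rangle$, with generator $\pi^b$.
If $\deg\tilde P=0$ there is nothing to prove. Otherwise $M_1\Lotimes M_1$ is the Koszul complex of
$\tilde P(x_3),\tilde Q(x_3),\tilde P(x_4),\tilde Q(x_4)$ over $\cO_K[x_3,x_4]$.
Replace these elements by their sums and differences. The two sums form a regular sequence with regular quotient ring $R$, as one sees by solving for the
constant terms of $\tilde P$ and $\tilde Q$. The two differences are $tP_1$ and $tQ_1$, where $t=x_4-x_3$ and $P_1,Q_1$ are $\tau$-invariant.
One has $R/\langle P_1,Q_1\rangle=\cO_{D^4}$, and $P_1,Q_1$ form a regular sequence or generate the unit ideal. The homology of the Koszul complex is therefore
$$H_0=R/\langle tP_1,tQ_1\rangle,\qquad H_1=(R/tR)\cdot(Q_1e_1-P_1e_2),\qquad H_2=0,$$
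where $e_1,e_2$ are the Koszul generators belonging to the differences.
As $\tau$ changes the sign of $e_1$ and $e_2$, and acts trivially on $R/tR$, it acts on $H_1$ as $-1$.
So $\Sym^2M_1$ is the invariant part of $H_0$. The multiplication $H_0\rar M_2$ is reduction modulo $t$; it is onto, with kernel $t\,\cO_{D^4}$.

Globally, this says that restriction from $D^3\times_{D^2}D^3$ to $D^4$ identifies the kernel of $\nu$ on $\Sym^2M_1$
with the $\tau$-invariant part of the ideal generated locally by $t\,\pi(x_3)\pi(x_4)$.
Twisting by $\cO(1)$ supplies the factor $x_2-x_1$, and the product of all these factors is $\Delta$. This proves the claim.

\smallskip

By Lemma~\ref{extension}, $\iota_*\cG^+$ has projective dimension at most $4$. Its support has codimension at least $4$.
So it is zero or perfect of codimension $4$, and the same is true of $\mathcal{E}xt^4(\iota_*\cG^+,\cO_Y)$.
By duality for the finite map $\epsilon$, the latter restricts on $V$ to the $\tau$-invariant part of $\epsilon_*\omega_{D^4}(A)$.
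By Lemma~\ref{alternating} (ii), this is $\cG^-$. Thus $\cG^-$ is $4$-extendable, and so is its direct summand $\cS_4^0$.
\qed

\begin{thm}\label{any_corank}
If $D$ is the image of a stable germ $(\C^{N-1},S)\rar(\C^N,0)$ of any corank, then $\pd\Omega^p(\log D)\leq p$ for $p\leq 4$.
\end{thm}
\demo
By Theorem~\ref{corank_one} (i), the restriction of $\Omega^p(\log D)$ to $V$ is assembled from $\Omega^p_V$ and the sheaves $\cS_k^{p-k}$, $1\leq k\leq p$.
Each of these is $p$-extendable. This is clear for $\Omega^p_V$ and for $k=1$, and follows from Propositions~\ref{k2}, \ref{k3} and \ref{k4} for $k=2,3,4$.
Since $\Omega^p(\log D)$ is reflexive, it is the direct image of its restriction to $V$. Apply Lemma~\ref{extension}.
\qed

\subsection{The conjecture}

\begin{thm}\label{main}
Let $f:(\C^n,S)\rar(\C^{n+1},0)$ be ${\mathcal A}$-finite, with $n\geq 2$, and let $g$ be a reduced equation of its image.
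Assume that $n\leq 5$, or that $f$ has corank at most one. Then:
\begin{itemize}
\item[{\rm (i)}] $\mu_I(f)=\acod(f)+\dim\,\langle g,J_g\rangle/J_g$.
\item[{\rm (ii)}] $\acod(f)\leq\mu_I(f)$, with equality if and only if $g\in J_g$. In particular, equality holds if $f$ is weighted homogeneous.
\item[{\rm (iii)}] If $n\geq 3$, then $\mu_I(f)=\dim J_g^{\sat}/J_g$ and $\acod(f)=\dim J_g^{\sat}/\langle g,J_g\rangle$.
\end{itemize}
\end{thm}
\demo
The germ $f$ is admissible, and a stable unfolding of it has the same corank.
The hypothesis of Theorem~\ref{criterion} holds by Theorem~\ref{any_corank} if $n\leq 5$, and by Theorem~\ref{corank_one} (ii) in corank at most one.
Hence $\mu_I(f)=\dim\bar I/J_g$, and Proposition~\ref{module} gives (i) and (iii).
Item (ii) follows from (i). Indeed, the image of a weighted homogeneous germ has a weighted homogeneous equation $g$, and $g\in J_g$ by the Euler relation.
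\qed

\smallskip

The case $n=1$ is \cite{Mo2}. The following classical family shows how the formulas specialize to the invariants of hypersurface singularities.

\begin{exm}
Let $n\geq 3$, let $h\in\C\{x_1,\ldots,x_{n-1}\}$ have an isolated singularity, and consider the fold map $f(x,t)=(x,\,t^2,\,t^3+t\,h(x))$.
In target coordinates $(x,v,w)$ the image has equation $g=w^2-v(v+h)^2$. One finds
$$J_g=\langle w\rangle+(v+h)\,\langle 3v+h,\ vh_{x_1},\ldots,vh_{x_{n-1}}\rangle,\qquad J_g^{\sat}=\langle w\rangle+(v+h)\,\langle v,h\rangle.$$
So $J_g^{\sat}/J_g\simeq\langle h\rangle/hJ_h$ is the Milnor algebra of $h$, and $g$ corresponds to a nonzero scalar multiple of the class of $h$ in that algebra.
Theorem~\ref{main} returns $\mu_I(f)=\mu(h)$ and $\acod(f)=\tau(h)$.
\end{exm}

Theorem~\ref{criterion} is valid throughout the nice dimensions, so the remaining cases of the conjecture would follow from a positive answer to the next question.
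Our method stops at $p=4$, which is the limit imposed by (\ref{seven}) in Lemma~\ref{extension}.

\begin{quest}
Let $D$ be the image of a stable germ of corank at least two. Is $\pd\Omega^p(\log D)\leq p$ for $5\leq p\leq 13$?
\end{quest}

\end{document}
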